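\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand\orpr[2]{\langle#1,#2\rangle}
\newcommand\GCH{\mathsf{GCH}}
\newcommand\PFA{\mathsf{PFA}}
\newcommand\ZFC{\mathsf{ZFC}}
\newcommand\dee{\mathfrak{d}}
\newcommand\dom{\operatorname{dom}}
\newcommand\ran{\operatorname{ran}}
\newcommand\preim{^\gets}
\newcommand\bbC{\mathbb{C}}
\newcommand\bbP{\mathbb{P}}
\newcommand\bbQ{\mathbb{Q}}

\theoremstyle{plain}
\newtheorem*{introthm}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[subsection]

\theoremstyle{remark}
\newtheorem*{intro-question}{Question}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The Toronto problem]{The Toronto problem and Cohen reals}
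\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in the Cohen model there is a non-discrete zero-dimensional
Hausdorff space of cardinality~$\aleph_1$ that is homeomorphic to all of its
uncountable subspaces.
Hence the answer to the Toronto problem is independent of~$\ZFC$.

The construction works for every uncountable cardinal.
\end{abstract}

\maketitle

\section*{Introduction}

Two old problems in set-theoretic topology are named after cities, and both
ask whether a countable set can do the work of an uncountable one.
The Katowice problem asks whether the remainders $\omega_0^*$ and~$\omega_1^*$
can be homeomorphic.
A homeomorphism would force $2^{\aleph_0}=2^{\aleph_1}$, and in~\cite{CDHV}
Chodounsk\'y, Dow, Hart and de~Vries list a number of further consequences.
They obtain their main one, a non-trivial autohomeomorphism of~$\omega_0^*$,
by carrying a shift from one space over to the other.

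This paper is about the second problem.
A \emph{Toronto space} is a space that is homeomorphic to each of its subspaces
of full cardinality.
Discrete spaces have this property, and the Toronto problem,
see~\cite{Steprans}, reads
\begin{quote}
Must a Hausdorff Toronto space of cardinality~$\aleph_1$ be discrete?
\end{quote}

Here too a counting argument gives the first consequence of a counterexample;
we recall it in Section~\ref{sec:prelim}.

\begin{introthm}[Folklore]
If $2^{\aleph_0}<2^{\aleph_1}$ then every Hausdorff Toronto space of
cardinality~$\aleph_1$ is discrete.
Under~$\GCH$ this holds in all infinite cardinalities.
\end{introthm}

And here too more consequences are known.
A counterexample must be hereditarily separable, and scattered of
height~$\omega_1$.
If it is regular then it is an $S$-space, so that by Todor\v{c}evi\'c's theorem
\cite{Todorcevic} there is no regular counterexample under~$\PFA$.
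Brian's paper~\cite{Brian} has an account of the problem and further
restrictions.
The closest positive result that we know of is due to Gruenhage and
Moore~\cite{GM}.
They constructed countable scattered spaces that are homeomorphic to all of
their subspaces of the same Cantor-Bendixson height: in~$\ZFC$ for heights up
to~$\omega$, and consistently for all countable heights.
As far as we know the following has remained open, in every uncountable
cardinality.

\begin{intro-question}
Is it consistent that there is a non-discrete Hausdorff Toronto space?
\end{intro-question}

We show that it is.

\begin{mainthm}
Let $\lambda$ be an uncountable cardinal and let $\kappa$ be an infinite
cardinal with $\kappa^\lambda=\kappa$.
After adding $\kappa$~Cohen reals there is a non-discrete zero-dimensional
Hausdorff Toronto space of cardinality~$\lambda$.
All of its finite powers are hereditarily separable.
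\end{mainthm}

Adding $\aleph_2$~Cohen reals to a model of~$\GCH$ therefore produces a
counterexample to the Toronto problem.

In~\cite{CDHV} a hypothetical homeomorphism is given and one studies the
structure that it transports.
We proceed in the opposite order.
For each subset~$Y$ of our space~$X$ of full cardinality we take a generic
bijection from~$X$ onto~$Y$, and we declare everything that it transports to be
open.
The work lies in showing that the topology does not become discrete.

Section~\ref{sec:prelim} contains the preliminaries, among them the space that
we start from, and Section~\ref{sec:main} contains the proof of the Main
Theorem.
In Section~\ref{sec:consequences} we draw some consequences, one of which
concerns autohomeomorphisms of~$\omega_0^*$, and in
Section~\ref{sec:questions} we ask some questions.

\section{Preliminaries}\label{sec:prelim}

We say that a set~$A$ \emph{accumulates} at a point if every neighbourhood of
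that point contains infinitely many points of~$A$.
Coordinates of a tuple are indicated by subscripts and terms of a sequence of
tuples by superscripts.

Our reference for forcing is~\cite{Kunen}.
We let $\bbC$ be the tree of finite sequences of natural numbers;
adding $\kappa$~Cohen reals means forcing with the finite-support product of
$\kappa$~copies of~$\bbC$.
We use two standard facts.
First, $\bbC$ can be embedded densely in every countable atomless partial order
with a largest element, with the root going to that element.
Second, a finite-support product of countable partial orders has property~K:
every uncountable set of conditions has an uncountable pairwise compatible
subset.

\subsection{The counting argument}

The theorem quoted in the introduction comes from the following.

\begin{proposition}\label{prop:count}
If there is a non-discrete Hausdorff Toronto space of infinite
cardinality~$\lambda$ then there is an infinite cardinal $\mu<\lambda$ such that
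$\lambda\le2^{2^\mu}$ and $\lambda^\mu=2^\lambda$.
\end{proposition}

\begin{proof}
Let $X$ be such a space.
Of two disjoint non-empty open sets one, say~$U$, has a complement of
cardinality~$\lambda$.
If $x\in U$ then $\{x\}\cup(X\setminus U)$ has an isolated point, hence so does
every subspace of cardinality~$\lambda$.

Let $I$ be the set of isolated points of~$X$.
Then $|I|<\lambda$ because $X$ is not discrete.
The complement of the closure of~$I$ has no isolated points, so its cardinality
is less than~$\lambda$ as well.
The density,~$\mu$, of~$X$ is therefore less than~$\lambda$, and
$\lambda\le2^{2^\mu}$ because $X$ is Hausdorff.
There are at most $\lambda^\mu$ continuous maps from~$X$ to itself and each of
the $2^\lambda$~subsets of cardinality~$\lambda$ is the range of one of them.
\end{proof}

For $\lambda=\aleph_1$ this gives $2^{\aleph_0}=2^{\aleph_1}$.
Under~$\GCH$ the first condition on~$\mu$ fails if $\lambda$ is a limit cardinal
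and the second fails if $\lambda$ is a successor.

\subsection{Hereditary separability}

We use the familiar characterization, see~\cite{Roitman}:
a space is hereditarily separable iff for every sequence
$\langle z^\alpha:\alpha<\omega_1\rangle$ of points and every choice of
neighbourhoods $N^\alpha\ni z^\alpha$ there are $\alpha<\beta$ with
$z^\alpha\in N^\beta$.
No separation axioms are needed for this.

\begin{lemma}\label{lem:many}
In a hereditarily separable space there is, for any such sequences, a~$\beta$
for which $\{\alpha<\beta:z^\alpha\in N^\beta\}$ is infinite.
\end{lemma}

\begin{proof}
Otherwise the Pressing-Down Lemma yields a $\gamma<\omega_1$ and uncountably
many $\beta>\gamma$ for which this set is contained in~$\gamma$.
These~$\beta$ index a subsequence that violates the characterization.
\end{proof}

\subsection{A space to start from}

The next lemma is a standard generic construction of an $S$-space, of a kind
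that goes back to Hajnal and Juh\'asz~\cite{HJ}; see also~\cite{Roitman}.

\begin{lemma}\label{lem:base}
Let $\lambda$ be an uncountable cardinal.
After adding $\lambda$~Cohen reals there are sets~$U_\varepsilon$,
for $\varepsilon<\lambda$, such that
$\varepsilon\in U_\varepsilon\subseteq\varepsilon+1$ and such that the topology
on~$\lambda$ generated by these sets and their complements has hereditarily
separable finite powers.
\end{lemma}

\begin{proof}
Force with the finite partial functions from
$\{\orpr x\varepsilon:x<\varepsilon<\lambda\}$ to~$2$.
Let $c$ be the generic function and put
$U_\varepsilon=\{\varepsilon\}\cup\{x<\varepsilon:c(x,\varepsilon)=1\}$.

Let $p$ force that $\dot N^\alpha$ is a neighbourhood of~$\dot z^\alpha$ in the
$n$th power, for all $\alpha<\omega_1$.
For each~$\alpha$ take $p^\alpha\le p$, a finite set~$E^\alpha$ and a tuple
$z^\alpha\in(E^\alpha)^n$ such that the domain of~$p^\alpha$ consists of all
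increasing pairs from~$E^\alpha$, and such that $p^\alpha$ forces that
$\dot z^\alpha=z^\alpha$ and that $\dot N^\alpha$ contains the set
\[
\{y:(\forall i<n)(\forall\varepsilon\in E^\alpha)
    (y_i\in U_\varepsilon\leftrightarrow z^\alpha_i\in U_\varepsilon)\}.
\]
Every $\omega_1$-sequence of ordinals has a non-decreasing subsequence of
length~$\omega_1$.
With this and the $\Delta$-System Lemma we find $\alpha<\beta$ and an order
isomorphism $e:E^\alpha\to E^\beta$ that is the identity on
$R=E^\alpha\cap E^\beta$, carries $p^\alpha$ to~$p^\beta$ and $z^\alpha$
to~$z^\beta$, and satisfies $e(x)\ge x$ for all~$x$.

Extend the condition $p^\alpha\cup p^\beta$ to the pairs $\orpr x\varepsilon$
with $x\in E^\alpha\setminus R$, $\varepsilon\in E^\beta\setminus R$ and
$x<\varepsilon$, by giving such a pair the value~$1$ iff $p^\beta$ forces
$e(x)\in U_\varepsilon$.
The result forces, for all $x\in E^\alpha$ and $\varepsilon\in E^\beta$, that
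$x\in U_\varepsilon$ iff $e(x)\in U_\varepsilon$.
If $x$ or~$\varepsilon$ is in~$R$ this follows from the properties of~$e$.
Otherwise it holds by construction when $x<\varepsilon$, and both sides are
false when $x>\varepsilon$.
So we have forced $z^\alpha\in\dot N^\beta$.
\end{proof}

This topology is zero-dimensional and Hausdorff.
It is scattered, as is every finer topology, because the least element of a
non-empty set is isolated in that set.

\section{A non-discrete Toronto space}\label{sec:main}

In this section we prove the Main Theorem.
We first add $\lambda$~Cohen reals and call the resulting model~$V_0$; there
we still have $\kappa^\lambda=\kappa$.
We write $X$ for the set~$\lambda$ and we fix the sets~$U_\varepsilon$ from
Lemma~\ref{lem:base}.

In~$V_0$ let $\bbP$ be the finite-support product of copies of~$\bbC$ indexed
by~$\kappa\times\kappa$.
For $\xi\le\kappa$ let $\bbP_\xi$ be the part indexed by~$\xi\times\kappa$.
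Given a generic filter on~$\bbP$ we write $V_\xi$ for the corresponding
extension of~$V_0$ by~$\bbP_\xi$.
Thus $V_\kappa$ is an extension of the original model by $\kappa$~Cohen reals.

List the nice $\bbP$-names for subsets of~$X$ as
$\langle\dot Y_\xi:\xi<\kappa\rangle$, with each name occurring $\kappa$~times.
If $\dot Y_\xi$ is a $\bbP_\xi$-name whose value has cardinality~$\lambda$ then
we let $Y_\xi$ be that value; otherwise we put $Y_\xi=X$.
So $Y_\xi\in V_\xi$.
The cofinality of~$\kappa$ is larger than~$\lambda$, hence every subset of~$X$
of cardinality~$\lambda$ in~$V_\kappa$ is equal to~$Y_\xi$ for some~$\xi$.

\subsection{A larger set}

A set that is to be open in~$Y_\xi$ must be the trace of an open subset of~$X$,
and one has to say which.
We deal with this by letting our homeomorphisms be restrictions of permutations
of a larger set.

Let $\Omega$ be the set of pairs~$\orpr xf$, where $x\in X$ and
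$f:\kappa\to\kappa$ is zero at all but finitely many places.
For $\xi\le\kappa$ the \emph{$\xi$-tail} of $z=\orpr xf$ is the restriction
of~$f$ to~$[\xi,\kappa)$, and $\pi_\xi(z)$ is the point obtained from~$z$ by
replacing its $\xi$-tail by zeros.
We put $\Omega_\xi=\pi_\xi[\Omega]$ and we identify $\Omega_0$ with~$X$.
One should think of~$\Omega_{\xi+1}$ as consisting of $\kappa$~copies of every
point of~$\Omega_\xi$.

A permutation of~$\Omega_\xi$ extends to one of~$\Omega$: apply it
to~$\pi_\xi(z)$ and retain the $\xi$-tail of~$z$.
We call such an extension a \emph{$\xi$-permutation}.
If $\eta\ge\xi$ then a $\xi$-permutation is also an $\eta$-permutation;
in particular it commutes with~$\pi_\eta$ and maps $\Omega_\eta$ onto itself.

We shall construct, by recursion on $\xi<\kappa$, a $(\xi+1)$-permutation
$h_\xi\in V_{\xi+1}$ with $h_\xi[X]=Y_\xi$.
All choices are made through names fixed in~$V_0$, so that the
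group~$G_\xi$ generated by $\{h_\eta:\eta<\xi\}$ belongs to~$V_\xi$.
It consists of $\xi$-permutations.

\subsection{Topologies on the powers of $\Omega$}

Suppose $G_\xi$ is known.
For $n\ge1$ we let $\tau^n_\xi$ be the topology on~$\Omega^n$ generated by the
sets of the following three types:
\begin{enumerate}
\item $\{z:\pi_0(gz_i)\in U\}$,
\item $\{z:gz_i\neq z_j\}$, and
\item $\{z:z_i\neq c\}$.
\end{enumerate}
Here $g\in G_\xi$, \ $i,j<n$, \ $c\in\Omega$, and $U$ is one of the
sets~$U_\varepsilon$ or its complement in~$X$.
A \emph{basic set} is a finite intersection of such sets.
In larger models $\tau^n_\xi$ denotes the topology with the same basic sets, so
closures do not depend on the model.
If $\xi$ is a limit then every basic set of~$\tau^n_\xi$ is one
of~$\tau^n_\eta$ for some $\eta<\xi$.

As with the Zariski topologies of algebraic geometry, from which this device is
borrowed, inequations define open sets and $\tau^n_\xi$ is in general finer
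than the $n$th power of~$\tau^1_\xi$.
The hypothesis that we carry through the recursion is
\[
\text{in $V_\xi$ the space $\orpr{\Omega^n}{\tau^n_\xi}$ is hereditarily
separable, for every $n$.}
\tag{$\mathrm H_\xi$}
\]

\begin{claim}\label{claim:subst}
A map from $\Omega^n$ to~$\Omega^m$ each of whose coordinates is constant or of
the form $z\mapsto gz_i$, with $g\in G_\xi$, is continuous with respect
to~$\tau^n_\xi$ and~$\tau^m_\xi$.
\end{claim}

\begin{proof}
The preimage of a set of one of the three types is again such a set, or empty,
or all of~$\Omega^n$.
\end{proof}

Call a subset of~$\Omega$ \emph{saturated} if it is a union of fibres
of~$\pi_\xi$.

\begin{claim}\label{claim:saturated}
The topology $\tau^1_\xi$ is~$T_1$ and each of its basic sets is of the form
$O\setminus F$, where $O$ is open and saturated and $F$ is finite.
\end{claim}

\begin{proof}
If $g$ is a $\xi$-permutation then both $\pi_0(gz)$ and the truth of $gz\neq z$
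depend only on~$\pi_\xi(z)$.
The sets of type~(3) are the complements of the points.
\end{proof}

\begin{claim}\label{claim:tails}
If, in~$V_\xi$, the subspace $\Omega_\xi^n$ of $\orpr{\Omega^n}{\tau^n_\xi}$ is
hereditarily separable for every~$n$ then $(\mathrm H_\xi)$ holds.
\end{claim}

\begin{proof}
Let $N^\alpha$ be a basic neighbourhood of $z^\alpha\in\Omega^n$,
for $\alpha<\omega_1$.
After thinning out we may assume that for each~$i$ the map
$\alpha\mapsto z^\alpha_i$ is constant or injective, and that the set~$T$ of
pairs~$\orpr ij$ for which $z^\alpha_i$ and~$z^\alpha_j$ have the same
$\xi$-tail does not depend on~$\alpha$.

Of the sets that make up~$N^\beta$ keep those of type~(1), and those of type~(2)
with $\orpr ij\in T$, and let $M^\beta$ be their intersection.
It contains $\pi_\xi(z^\beta)$, where we apply $\pi_\xi$ coordinatewise.
By Lemma~\ref{lem:many} there is a~$\beta$ such that
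$\pi_\xi(z^\alpha)\in M^\beta$, and hence $z^\alpha\in M^\beta$, for infinitely
many $\alpha<\beta$.

A set of type~(2) with $\orpr ij\notin T$ contains every~$z^\alpha$, because the
members of~$G_\xi$ do not change $\xi$-tails.
A set of type~(3) that contains~$z^\beta$ contains~$z^\alpha$ for all but at
most one~$\alpha$.
So $z^\alpha\in N^\beta$ for some $\alpha<\beta$.
\end{proof}

The group $G_0$ is trivial and on~$X^n$ the topology~$\tau^n_0$ is the product
topology from Lemma~\ref{lem:base}.
This gives us~$(\mathrm H_0)$.

\subsection{Heights}

Now let $\xi<\kappa$, assume $(\mathrm H_\xi)$ and work in~$V_\xi$.
In this subsection and the next $\Omega$ carries the topology~$\tau^1_\xi$.

Let $W$ be a subset of~$X$ of cardinality~$\lambda$.
It is a scattered subspace of~$\Omega$; we write $W^{(\gamma)}$ for its
$\gamma$th derived set and $W_\gamma=W^{(\gamma)}\setminus W^{(\gamma+1)}$ for
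its $\gamma$th level.
The levels are discrete, hence countable by~$(\mathrm H_\xi)$.
If $\gamma<\lambda$ then $W^{(\gamma)}$ is therefore infinite, and so is its
dense subset~$W_\gamma$.

We extend the Cantor-Bendixson rank to all of~$\Omega$.
The \emph{height} $\rho_W(z)$ of a point~$z$ is the least~$\gamma$ such that
$W^{(\gamma)}$ does not accumulate at~$z$.

\begin{claim}\label{claim:heights}
Let $z\in\Omega$.
\begin{enumerate}
\item[(a)] $\rho_W(z)<\lambda$ and $\rho_W(z)=\rho_W(\pi_\xi(z))$;
      if $z\in W_\gamma$ then $\rho_W(z)=\gamma$.
\item[(b)] There is a neighbourhood~$O$ of~$z$ such that
      $\rho_W(b)\le\rho_W(z)$ for all $b\in O$, with strict inequality if
      $b\in W\setminus\{z\}$.
\item[(c)] If $\gamma<\rho_W(z)$ then $W_\gamma$ accumulates at~$z$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) The neighbourhood $\pi_0\preim[U_{\pi_0(z)}]$ of~$z$ contains fewer than
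$\lambda$~points of~$W$, so it misses~$W_\gamma$ for some $\gamma<\lambda$.
Being open it then misses~$W^{(\gamma)}$.
The other statements follow from Claim~\ref{claim:saturated}: the same sets
accumulate at~$z$ and at~$\pi_\xi(z)$, and the topology is~$T_1$.

(b) Take an open~$O$ such that $z\in O$ and
$O\cap W^{(\rho_W(z))}\subseteq\{z\}$.

(c) If $O$ is open then $O\cap W_\gamma$ is dense in~$O\cap W^{(\gamma)}$, so if
the first set is finite then so is the second.
\end{proof}

Next we divide $\Omega_{\xi+1}$ into countably infinite sets.
For $\gamma<\lambda$ let $R_\gamma=\{z\in\Omega_\xi:\rho_W(z)=\gamma\}$;
this set contains~$W_\gamma$.
Use $(\mathrm H_\xi)$ to choose a countable dense subset~$D_\gamma$
of~$R_\gamma$.
The set
\[
L_\gamma=\{z\in\Omega_{\xi+1}\setminus W:\rho_W(z)=\gamma\}
\]
has cardinality~$\kappa$ and for every $d\in D_\gamma$ it contains
$\kappa$~points of the fibre~$\pi_\xi\preim(d)$.
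So we can partition~$L_\gamma$ into countable sets~$W_{\gamma,\iota}$,
for $\iota<\kappa$, each of which meets each of these fibres in an infinite
set.
We call the sets $W_\gamma$ and~$W_{\gamma,\iota}$, for $\gamma<\lambda$ and
$\iota<\kappa$, the \emph{$W$-blocks}.
They form a partition of~$\Omega_{\xi+1}$.

\begin{claim}\label{claim:blocks}
If $z\in\Omega$ and $\gamma\le\rho_W(z)$ then every $W_{\gamma,\iota}$
accumulates at~$z$.
\end{claim}

\begin{proof}
By Claim~\ref{claim:saturated} it suffices to consider a saturated open
set~$O$ that contains~$z$.
It meets~$R_\gamma$: it contains~$\pi_\xi(z)$, which suffices if
$\gamma=\rho_W(z)$, and it meets~$W_\gamma$ if $\gamma<\rho_W(z)$.
So $O$ contains a point~$d$ of~$D_\gamma$, and with it the whole
fibre~$\pi_\xi\preim(d)$.
\end{proof}

\subsection{The permutation $h_\xi$}

We write $Y$ for the set~$Y_\xi$ that is to be dealt with at this stage, and we
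form the $X$-blocks and the $Y$-blocks.
An $X$-block and a $Y$-block with the same indices are each other's
\emph{partners}.

Let $\bbQ$ be the set of finite partial injections from $\Omega_{\xi+1}$ to
itself that send points of an $X$-block to points of its partner, ordered by
reverse inclusion.
This is a finite-support product of $\kappa$~countable atomless partial orders.
Hence the part of~$\bbP$ indexed by~$\{\xi\}\times\kappa$ can be embedded densely
in~$\bbQ$, and after fixing an embedding we can regard $V_{\xi+1}$ as a
$\bbQ$-generic extension of~$V_\xi$.
The union of the generic filter is a permutation of~$\Omega_{\xi+1}$ that maps
every $X$-block onto its partner, and hence $X$ onto~$Y$.
We let $h=h_\xi$ be the corresponding $(\xi+1)$-permutation.

Conditions act on~$\Omega$ in the same way.
If $s\in\bbQ$ and $\pi_{\xi+1}(z)\in\dom s$ then $s(z)$ is obtained by
applying~$s$ to~$\pi_{\xi+1}(z)$ and retaining the $(\xi+1)$-tail of~$z$; we
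define $s^{-1}(z)$ likewise.
The notations $\dom s$ and $\ran s$ continue to refer to finite subsets
of~$\Omega_{\xi+1}$.
If $s(z)$ is defined then $s$ forces $hz=s(z)$, and
$\rho_Y(s(z))=\rho_X(z)$ by Claim~\ref{claim:heights}(a).

The following is all that we need to know about heights and blocks.

\begin{claim}\label{claim:partner}
Let $s\in\bbQ$ and suppose $s(z)=z'$.
Then $z$ has a neighbourhood~$O$ such that for every
$b\in O\cap\Omega_{\xi+1}$ other than~$z$ the partner of the $X$-block of~$b$
accumulates at~$z'$.
The same holds with $z$ and~$z'$ interchanged and with $Y$ in place of~$X$.
\end{claim}

\begin{proof}
Take $O$ as in Claim~\ref{claim:heights}(b), for $W=X$, and let
$\gamma=\rho_X(b)$.
If $b\in X$ then $\gamma<\rho_X(z)=\rho_Y(z')$ and the partner is the
$\gamma$th level of~$Y$; apply Claim~\ref{claim:heights}(c).
If $b\notin X$ then $\gamma\le\rho_Y(z')$ and the partner is
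some~$Y_{\gamma,\iota}$; apply Claim~\ref{claim:blocks}.
The second statement is proved in the same way.
\end{proof}

\subsection{Approximating new open sets by old ones}

A \emph{program} in the variables $z_0$, \dots,~$z_{n-1}$ is a finite list of
instructions that define further variables $z_n$, \dots,~$z_{m-1}$.
Each instruction has one of the forms
\[
z_k=gz_i\quad(g\in G_\xi),\qquad z_k=hz_i,\qquad z_k=h^{-1}z_i,
\]
where $i<k$.
Programs belong to~$V_\xi$, and in~$V_{\xi+1}$ a program determines a map
$\Phi:\Omega^n\to\Omega^m$ that lists the values of all its variables.
Every basic set of~$\tau^n_{\xi+1}$ can be written as~$\Phi\preim[N]$ for some
program~$\Phi$ and some basic set~$N$ of~$\tau^m_\xi$: let the program calculate
the finitely many points~$gz_i$, with $g\in G_{\xi+1}$, that occur in the
description of the set.

A condition~$s$ \emph{computes}~$\Phi(z)$ if we can run the program on~$z$ with
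$s$ in place of~$h$ without meeting an undefined value.
Such a condition forces the outcome to be~$\Phi(z)$, and the conditions that
compute~$\Phi(z)$ form a dense set.

Finally let $s\in\bbQ$, $z\in\Omega^n$ and $a\in\Omega_{\xi+1}^n$.
We say that $t\in\bbQ$ is \emph{admissible} for $s$, $z$ and~$a$ if
$t\supseteq s$ and every element of~$t\setminus s$ is of the
form~$\orpr{a_k}{a_j}$, where $s(z_k)=z_j$.
Thus the new part of~$t$ only does to~$a$ what $s$ does to~$z$.
Note that $s$ itself is always admissible.

The next claim is the main step in the proof.

\begin{claim}\label{claim:main}
Suppose that $s$ computes~$\Phi(z)$ and that $N$ is a $\tau^m_\xi$-open set that
contains the outcome.
Then $z$ has a $\tau^n_\xi$-neighbourhood~$O$ with the following property.
Whenever $a\in O\cap\Omega_{\xi+1}^n$ and $t$ is admissible for $s$, $z$ and~$a$
there is a condition $t'\supseteq t$ that computes~$\Phi(a)$, with outcome
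in~$N\cap\Omega_{\xi+1}^m$, and that is admissible for $s$, $\Phi(z)$
and~$\Phi(a)$.
\end{claim}

\begin{proof}
It suffices to treat programs with one instruction.
For a longer program one then chooses the neighbourhoods going backwards from
the last instruction, and extends $t$ going forwards from the first.

If the instruction is $z_n=gz_i$ then we take
$O=\{a:\orpr a{ga_i}\in N\}$ and $t'=t$.

The other two instructions are symmetric, so we consider $z_n=hz_i$.
We thus have $z_n=s(z_i)$.
Let $O$ be the set of all $a\in\Omega^n$ that satisfy
\begin{enumerate}
\item[(i)] $\orpr a{z_n}\in N$, and also $\orpr a{a_j}\in N$ for all $j<n$ with
      $z_j=z_n$;
\item[(ii)] $a_i\notin\dom s\setminus\{z_i\}$, and $a_i\neq a_k$ for all $k<n$
      with $z_i\neq z_k$;
\item[(iii)] $a_i$ belongs to a fixed open neighbourhood of~$z_i$ as in
      Claim~\ref{claim:partner}.
\end{enumerate}
This set contains~$z$ and it is open, by Claim~\ref{claim:subst} and the
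definition of~$\tau^n_\xi$.
Let $a$ and~$t$ be given.
There are three cases.

If $a_i\in\dom s$ then $a_i=z_i$ by~(ii), so that $t(a_i)=z_n$.
By~(i) we can take $t'=t$.

If $a_i\in\dom t\setminus\dom s$ then, as $t$ is admissible, there are $k,j<n$
with $a_i=a_k$, $t(a_i)=a_j$ and $s(z_k)=z_j$.
By~(ii) we have $z_k=z_i$ and hence $z_j=z_n$.
By~(i) we can again take $t'=t$.

If $a_i\notin\dom t$ then $a_i\neq z_i$; for otherwise
$z_i\in\Omega_{\xi+1}$, and then $z_i\in\dom s$ because $s(z_i)$ is defined.
So by~(iii) the partner~$B$ of the $X$-block of~$a_i$ accumulates at~$z_n$.
The set $\{y:\orpr ay\in N\}$ is open by Claim~\ref{claim:subst} and it
contains~$z_n$ by~(i).
It therefore contains a point~$y$ of~$B\setminus\ran t$, and
$t'=t\cup\{\orpr{a_i}y\}$ is as required.
\end{proof}

Our first application is that old sets keep their closures.
For this we no longer keep $\xi$ fixed.

\begin{claim}\label{claim:closure}
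Let $\eta\le\zeta\le\kappa$ and suppose $h_\xi$ has been constructed for all
$\xi<\zeta$.
Let $A\in V_\eta$ be a subset of~$\Omega_\eta^n$ and let $z\in\Omega^n$.
If $z$ is in the $\tau^n_\eta$-closure of~$A$ then it is in the
$\tau^n_\zeta$-closure of~$A$.
\end{claim}

\begin{proof}
We use induction on~$\zeta$; at limits there are no new basic sets.
Suppose that $\xi\ge\eta$ and that $z$ is in the $\tau^n_\xi$-closure of~$A$.
Consider a program~$\Phi$ and a basic set~$N$ of~$\tau^m_\xi$, and let $s$
compute~$\Phi(z)$ with outcome in~$N$.
The neighbourhood~$O$ from Claim~\ref{claim:main} contains a point~$a$ of~$A$,
and with $t=s$ we obtain an extension of~$s$ that forces $a\in\Phi\preim[N]$.
By genericity, if $\Phi\preim[N]$ contains~$z$ then it meets~$A$.
\end{proof}

\subsection{Keeping the recursion going}

We now show, by induction, that $(\mathrm H_\xi)$ is forced for all
$\xi\le\kappa$.

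\begin{claim}
If $(\mathrm H_\xi)$ holds then so does $(\mathrm H_{\xi+1})$.
\end{claim}

\begin{proof}
We work in~$V_\xi$.
By Claim~\ref{claim:tails} we need only consider a condition~$s\in\bbQ$ that
forces, for all $\alpha<\omega_1$, that $\dot z^\alpha\in\Omega_{\xi+1}^n$ and
that $\dot N^\alpha$ is a basic $\tau^n_{\xi+1}$-neighbourhood
of~$\dot z^\alpha$.

For each~$\alpha$ take $s^\alpha\supseteq s$, a point~$z^\alpha$, a
program~$\Phi_\alpha$ and a set~$N^\alpha$, basic at stage~$\xi$, such that
$s^\alpha$ computes~$\Phi_\alpha(z^\alpha)$ and forces $\dot z^\alpha=z^\alpha$
and $\dot N^\alpha=\Phi_\alpha\preim[N^\alpha]$.
Lengthen $z^\alpha$ to a tuple~$w^\alpha$ by appending the points of
$\dom s^\alpha\cup\ran s^\alpha$.
We regard the new coordinates as variables that $\Phi_\alpha$ and~$N^\alpha$
ignore, and we apply Claim~\ref{claim:main} to obtain a neighbourhood~$O^\alpha$
of~$w^\alpha$.

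After thinning out we may assume that the~$s^\alpha$ are pairwise compatible,
that the~$w^\alpha$ all have the same length~$l$, and that there is one set
$J\subseteq l\times l$ such that
$s^\alpha=\{\orpr{w^\alpha_k}{w^\alpha_j}:\orpr kj\in J\}$ for all~$\alpha$.
By~$(\mathrm H_\xi)$ there are $\alpha<\beta$ with $w^\alpha\in O^\beta$.
The condition $s^\alpha\cup s^\beta$ is admissible for $s^\beta$, $w^\beta$
and~$w^\alpha$.
So it has an extension that forces $\Phi_\beta(z^\alpha)\in N^\beta$, that is,
$\dot z^\alpha\in\dot N^\beta$.
\end{proof}

\begin{claim}
If $\zeta\le\kappa$ is a limit and $(\mathrm H_\xi)$ is forced for all
$\xi<\zeta$ then $(\mathrm H_\zeta)$ is forced.
\end{claim}

\begin{proof}
We work in~$V_0$.
Let $\langle\dot z^\alpha:\alpha<\omega_1\rangle$ be a sequence of
$\bbP_\zeta$-names for points of~$\Omega_\zeta^n$.
Let $M$ be a countable elementary substructure of a large enough~$H(\theta)$
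that contains $\zeta$, $\bbP$, $\Omega$, the sequence of the~$U_\varepsilon$,
the sequence of the~$\dot z^\alpha$, and the sequence of names for the~$h_\xi$
with $\xi<\zeta$.
Put $\delta=M\cap\omega_1$ and $\eta=\sup(M\cap\zeta)$, and let $\dot A$ be a
name for $\{\dot z^\alpha:\alpha<\delta\}$.
We show that $\dot z^\delta$ is forced to be in the $\tau^n_\zeta$-closure
of~$\dot A$; by Claim~\ref{claim:tails} this suffices.

If $\alpha<\delta$ then $M$ contains a maximal antichain of conditions that
decide~$\dot z^\alpha$.
As this antichain is countable its members and the values that they decide
belong to~$M$, and hence to~$\bbP_\eta$ and~$\Omega_\eta^n$ respectively.
So $\dot A$ is forced to be an element of~$V_\eta$ and a subset
of~$\Omega_\eta^n$.
By Claim~\ref{claim:closure} it is enough to show that $\dot z^\delta$ is forced
to be in the $\tau^n_\eta$-closure of~$\dot A$.

Suppose not.
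As $\eta$ is a limit there are $q\in\bbP_\zeta$, $\xi\in M\cap\zeta$, a
point~$z$, and a $\bbP_\xi$-name~$\dot N$ for a basic set of~$\tau^n_\xi$ such
that $q$ forces
\[
\dot z^\delta=z\in\dot N\quad\text{and}\quad\dot N\cap\dot A=\emptyset .
\]
By enlarging~$\xi$ within $M\cap\zeta$ we ensure that the support of~$q$ misses
$[\xi,\eta)\times\kappa$.
Let $K$ be a generic filter on~$\bbP_\xi$ that contains the restriction of~$q$,
and let $N$ be the value of~$\dot N$.
In~$V_0[K]$ let $B$ be the set of those $y\in\Omega_\zeta^n$ for which there are
$\alpha<\omega_1$ and $r\in\bbP_\zeta$ such that the restriction of~$r$
to~$\xi\times\kappa$ is in~$K$ and $r$ forces $\dot z^\alpha=y$.

We have $z\in B\cap N$ and $B\in M[K]$.
By~$(\mathrm H_\xi)$ and elementarity $M[K]$ contains a countable
$\tau^n_\xi$-dense subset of~$B$, so there is a point $y\in B\cap N\cap M[K]$.
We can find witnesses $\alpha$ and~$r$ for~$y$ in~$M[K]$, and they belong to~$M$
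because $\bbP_\xi$ is ccc.
Thus $\alpha<\delta$ and $r\in\bbP_\eta$.
Outside $\xi\times\kappa$ the supports of~$q$ and~$r$ are disjoint, so $K$ can be
extended to a generic filter on~$\bbP_\zeta$ that contains both.
In the resulting model $y=z^\alpha\in N\cap A$, which contradicts the choice
of~$q$.
\end{proof}

\subsection{The space}

The recursion is now complete and we move to~$V_\kappa$.
Give $\Omega$ the topology generated by the sets of type~(1) alone, that is, by
the sets
\[
\{z:\pi_0(gz)\in U_\varepsilon\}\qquad(g\in G_\kappa,\ \varepsilon<\lambda)
\]
and their complements, and give $X$ the subspace topology.

The space $X$ is zero-dimensional, and it is Hausdorff because its topology
refines the one from Lemma~\ref{lem:base}.
The product topology on~$X^n$ is coarser than the one induced
by~$\tau^n_\kappa$, so by~$(\mathrm H_\kappa)$ it is hereditarily separable.
Since $X$ is uncountable it follows that $X$ is not discrete.

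Every element of~$G_\kappa$ permutes the generating sets and so is an
autohomeomorphism of~$\Omega$.
If $Y\subseteq X$ has cardinality~$\lambda$ then $Y=Y_\xi$ for some~$\xi$, and
$h_\xi$ maps $X$ homeomorphically onto~$Y$.
This proves the Main Theorem.\qed

\section{Some consequences}\label{sec:consequences}

The Main Theorem and Proposition~\ref{prop:count} together give the following.

\begin{corollary}
If $\ZFC$ is consistent then the statement ``every Hausdorff Toronto space of
cardinality~$\aleph_1$ is discrete'' is independent of~$\ZFC$.
The same is true with ``regular'' in place of ``Hausdorff''.\qed
\end{corollary}

The extension in the Main Theorem does not depend on~$\lambda$, so we can have
many cardinalities at once.

\begin{corollary}
Let $\kappa$ be uncountable with $\kappa^{<\kappa}=\kappa$ and add
$\kappa$~Cohen reals.
Then there is a non-discrete zero-dimensional Hausdorff Toronto space in every
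uncountable cardinality below the continuum.\qed
\end{corollary}

\begin{remark}
Suppose we add $\kappa$~Cohen reals, where $\kappa^{\aleph_0}=\kappa$.
In the extension $2^{\aleph_0}$ is equal to~$\kappa$ and $2^{\aleph_1}$ is equal
to the~$\kappa^{\aleph_1}$ of the ground model.
So in these models the counting argument is the only obstruction:
the Toronto problem has a counterexample iff $2^{\aleph_0}=2^{\aleph_1}$.
\end{remark}

\begin{remark}
The homeomorphisms that we obtain are of a simple kind.
Embed $X$ in the Cantor cube $2^{G_\kappa\times\lambda}$ by putting
$e(x)(g,\varepsilon)=1$ iff $\pi_0(gx)\in U_\varepsilon$.
Then $e(h_\xi x)(g,\varepsilon)=e(x)(gh_\xi,\varepsilon)$.
Thus every subset of~$e[X]$ of full cardinality is the image of~$e[X]$ under a
permutation of the coordinates.
\end{remark}

Finally we return to~$\omega_0^*$.
A permutation of~$\omega_0$ induces an autohomeomorphism of~$\omega_0^*$ that
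is, in the terminology of~\cite{CDHV}, trivial.
There are only $2^{\aleph_0}$ of these, yet they can be enough to move an
uncountable disjoint family onto each of its uncountable subfamilies.

\begin{corollary}
In the model of the Main Theorem there is a family of $\lambda$~pairwise
disjoint non-empty closed subsets of~$\omega_0^*$ such that every subfamily of
cardinality~$\lambda$ is the image of the whole family under a trivial
autohomeomorphism.
\end{corollary}

\begin{proof}
The space~$X$ is scattered and separable, so its isolated points form a
countably infinite dense set, which we identify with~$\omega_0$.
For a non-isolated point~$x$ let $K_x$ be the intersection of the sets
$(O\cap\omega_0)^*$, where $O$ runs through the neighbourhoods of~$x$.
These closed sets are non-empty, and they are pairwise disjoint because $X$ is
Hausdorff.

Let $A$ be a set of $\lambda$~non-isolated points.
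The set of isolated points of the subspace $\omega_0\cup A$ is~$\omega_0$.
So a homeomorphism $h:X\to\omega_0\cup A$ restricts to a permutation
of~$\omega_0$, and the induced autohomeomorphism maps $K_x$ onto~$K_{h(x)}$ for
all~$x$.
\end{proof}

\section{Some questions}\label{sec:questions}

The equality $2^{\aleph_0}=2^{\aleph_1}$ does not by itself produce a regular
counterexample to the Toronto problem, since it holds under~$\PFA$.
That argument says nothing about non-regular spaces.

\begin{question}
Does $2^{\aleph_0}=2^{\aleph_1}$ imply that there is a non-discrete Hausdorff
Toronto space of cardinality~$\aleph_1$?
Is there one under~$\PFA$?
\end{question}

The second item on the list of consequences in~\cite{CDHV} is $\dee=\aleph_1$.
In our models $\dee=2^{\aleph_0}$, and the proof of Claim~\ref{claim:main}
depends on the conditions being finite.

\begin{question}
Is the existence of a non-discrete Hausdorff Toronto space of
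cardinality~$\aleph_1$ consistent with $\dee=\aleph_1$?
\end{question}

All our examples are separable, whereas Proposition~\ref{prop:count} only asks
for a density below the cardinality.

\begin{question}
Can a non-discrete Hausdorff Toronto space be non-separable?
\end{question}

\end{document}
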